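\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\re}{\mathrm{R}}
\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
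\DeclareMathOperator{\Aut}{Aut}
\title{R-equivalence of torsors over a $p$-adic field:\\
Brauer classes and wild inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite group scheme of order prime to $p$, not necessarily
constant, over a $p$-adic field. We show that the R-equivalence classes of
$G$-torsors are those of the subgroup fixed by wild inertia. When the residue
field is large, they are the Brauer equivalence classes of that subgroup. Two
consequences follow. For torsors under an arbitrary linear algebraic group,
R-equivalence is Brauer equivalence as soon as $p$ is large. In the opposite
direction, over every $p$-adic field there are homogeneous spaces with
constant unramified Brauer group, all of whose rational points are rationally
equivalent, and which have arbitrarily many R-equivalence classes.
\end{abstract}

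\noindent\textsl{AMS classification 2020:} 12G05, 14G20, 14H30, 14F22.

\section{Introduction}

\subsection{Three equivalence relations.}\label{three}
Let $H$ be a linear algebraic group over a field $K$ of characteristic $0$.
Two $H$-torsors over $K$ are \emph{elementarily R-equivalent} if they are the
fibres, at two rational points, of an $H$-torsor on an open subset of
$\PP^1_K$. This relation generates \emph{R-equivalence}. We write
$\HH^1(K,H)/\re$ for the set of classes.

Embed $H$ in some $\SL_a$, put $V_H=\SL_a/H$, and let $V_H^c$ be a smooth
projective compactification of $V_H$. Taking fibres of $\SL_a\to V_H$
identifies $\SL_a(K)\backslash V_H(K)$ with $\HH^1(K,H)$. Suppose that the
torsors $X,Y$ correspond to points $x,y$. We call them \emph{rationally
equivalent} if $x=y$ in $\mathrm{CH}_0(V^c_H)$, and \emph{Brauer equivalent}
if $\alpha(x)=\alpha(y)$ for all $\alpha\in\Br V_H^c$. As is well known, these
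notions do not depend on the choices, and
\[
\text{R-equivalent}\ \Longrightarrow\ \text{rationally equivalent}\
\Longrightarrow\ \text{Brauer equivalent}.
\]

Suppose that $K$ is $p$-adic. For groups of multiplicative type the three
relations agree, by the theory of flasque resolutions \cite{CTS}. For a
\emph{constant} finite group of order prime to $p$, Gille \cite{Gi} proved that
there is a single class. Moret-Bailly \cite{MB} recast that proof as a Galois
d\'evissage and extended it to higher local fields. He points out
\cite[1.4.2]{MB} that the method does not reach general finite \'etale group
schemes. These are our subject.

\subsection{Notation.}\label{nota}
From now on $K$ is a finite extension of $\QQ_p$, with uniformizer $\varpi$
and residue field $k=\FF_q$. We denote by $P\subset\gal_K$ the wild inertia
group. Finite \'etale $K$-schemes are viewed as $\gal_K$-sets.

Let $G$ be a finite $K$-group scheme of order prime to $p$. The fixed points
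of $P$ form a $K$-subgroup $G^P$. If $X$ is a $G$-torsor, then $X^P$ is a
$G^P$-torsor (see \ref{fixed}). We say that $G$ is \emph{tame} if its order is
prime to $p$ and $G^P=G$.

\begin{thm}\label{main}
For every $n\geq1$ there is an integer $q_0(n)$ with the following property.
Suppose that $q\geq q_0(n)$, and let $G$ be a finite $K$-group scheme whose
order is at most $n$ and prime to $p$. For two $G$-torsors $X$ and $Y$ over
$K$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $X$ and $Y$ are elementarily R-equivalent;
\item[\rm(ii)] $X$ and $Y$ are R-equivalent;
\item[\rm(iii)] the $G^P$-torsors $X^P$ and $Y^P$ are Brauer equivalent.
\end{enumerate}
\end{thm}

The passage from $G$ to $G^P$ requires no assumption on $q$:

\begin{thm}\label{wild}
For every $K$ and every finite $K$-group scheme $G$ of order prime to $p$, the
natural map $\HH^1(K,G^P)/\re\to\HH^1(K,G)/\re$ is bijective.
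\end{thm}

The Brauer classes attached to $G^P$ therefore give invariants of
R-equivalence for $G$. They need not come from Brauer classes attached to $G$,
and they need not even respect rational equivalence:

\begin{thm}\label{example}
For every $p$-adic field $K$ and every integer $m$, there is a finite
nilpotent $K$-group scheme $G$ of order prime to $p$ such that:
\begin{enumerate}
\item[\rm(i)] $\Br V_G^c=\Br K$;
\item[\rm(ii)] all $G$-torsors over $K$ are rationally equivalent;
\item[\rm(iii)] $\HH^1(K,G)/\re$ has at least $m$ elements.
\end{enumerate}
\end{thm}

For groups of bounded size, finite or not, this phenomenon is confined to
small primes:

\begin{thm}\label{linear}
For every $d$ there is an integer $p_0(d)$ with the following property.
Suppose that $p\geq p_0(d)$, and let $H$ be a linear algebraic $K$-group of
dimension at most $d$, with at most $d$ geometric components. Then
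R-equivalence and Brauer equivalence coincide on $\HH^1(K,H)$.
\end{thm}

\subsection{Remarks on the hypotheses and on earlier work.}

\subsubsection{}
The bound on $q$ in \ref{main} is used once, to find a rational point on a
geometrically connected $k$-variety. I do not know whether it can be removed;
Gille's theorem for constant groups needs no such bound. Finite groups of
order divisible by $p$ are not treated here. For them, R-equivalence can be
nontrivial already in the constant case \cite[Appendix]{CT}.

\subsubsection{}
The idea of producing rational curves by applying the Lang--Weil estimate to a
moduli space, and then lifting, is that of Koll\'ar and Szab\'o \cite{KS}, who
use it for varieties with good reduction. Our moduli spaces are Hurwitz spaces
of covers of $\Gm$; for related spaces over punctured curves see \cite{EL}.
Their components are studied through the theorem of Conway and Parker, and
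through the lifting invariant of Ellenberg, Venkatesh and Westerland
\cite{EVW} in the form given by Wood \cite{Wo}. Marked central extensions also
come from \cite{EVW}. Santens \cite{Sa} has extended that invariant to
nonconstant group schemes and related it to the unramified Brauer group of
$BG$. We need a variant in which the group is ramified at $0$ and $\infty$ and
the cover is prescribed at both points. It is proved below. The equivalence of
(i) and (ii) in \ref{main} was already known \cite{MB2}.

\subsection{Plan of the article.}
In \S\,\ref{SecBr} we collect some simple facts on Brauer equivalence.
Theorem \ref{wild} is proved in \S\,\ref{SecWild}, by following a torsor along
the segment from $0$ to $\infty$ in the Berkovich line. In \S\,\ref{SecApp} we
deduce \ref{example} and \ref{linear} from \ref{main} and \ref{wild}.

The proof of \ref{main} is given in \S\,\ref{SecProof}. It uses certain covers
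of $\Gm$ over the residue field (\S\,\ref{SecLinks}), their classification up
to deformation (\S\,\ref{SecBraids}), and the action of Frobenius on that
classification (\S\,\ref{SecMarked}).

\section{Brauer equivalence: some simple facts}\label{SecBr}

\begin{lem}\label{basechange}
Brauer equivalent torsors remain so over every finite extension $L$ of $K$.
\end{lem}
\begin{proof}
Let $x,y\in V_H(K)$ be Brauer equivalent, and let $\alpha\in\Br(V_H^c)_L$.
The corestriction of $\alpha(x)-\alpha(y)$ is
$(\mathrm{cor}\,\alpha)(x)-(\mathrm{cor}\,\alpha)(y)=0$. For local fields the
corestriction $\Br L\to\Br K$ is injective.
\end{proof}

\begin{defi}\label{marked}
Let $1\to\mu_j\to\wt G\to G\to1$ be a central extension of finite $K$-group
schemes. A \emph{marking} assigns to every continuous homomorphism
$\varphi:\wh\ZZ(1)\to G(\ol K)$ a continuous lift
$\wt\varphi:\wh\ZZ(1)\to\wt G(\ol K)$. We require that the trivial
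homomorphism have the trivial lift, and that $\varphi\mapsto\wt\varphi$ commute
with conjugation by $G(\ol K)$ and with the action of $\gal_K$.
\end{defi}

\begin{lem}\label{liftmarked}
A $G$-torsor which is Brauer equivalent to the trivial torsor lifts to every
marked central extension of $G$.
\end{lem}
\begin{proof}
Let $\alpha\in\Br V_G$ be the image of the obstruction to lifting the torsor
$\SL_a\to V_G$ to $\wt G$. It vanishes at the origin, and $\HH^2(K,\mu_j)$
injects into $\Br K$. By purity, it suffices to show that $\alpha$ has no
residue along any divisor of $V_G^c$.

The completed function field at such a divisor is $\kappa(\!(u)\!)$, with
$\kappa\supset K$. Its Galois group is $\wh\ZZ(1)\rtimes\gal_\kappa$. A cocycle
for our torsor has the form $(i,\gamma)\mapsto\varphi(i)c(\gamma)$. Here $c$ is
a cocycle of $\gal_\kappa$, and $\varphi$ is a $\gal_\kappa$-equivariant
homomorphism from $\wh\ZZ(1)$ to the twisted group ${}_cG$. By the definition
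of a marking, $\wt\varphi:\wh\ZZ(1)\to{}_c\wt G$ is equivariant too. So the
cocycle lifts after twisting by $c$. The twisting formula
\cite[I, 5.7]{Se} shows that $\alpha$ equals the obstruction for $c$, which
comes from $\Br\kappa$.
\end{proof}

The next construction is of a standard type; compare \cite{CTS}.

\begin{lem}\label{abelian}
Let $\ell\neq p$ be an odd prime, and let $m\geq1$. There is a tame commutative
$K$-group scheme $A$, killed by $\ell$, with
$|\HH^1(K,A)/\re|\geq\ell^m$.
\end{lem}
\begin{proof}
Put $K'=K(\mu_\ell)$. The maximal abelian extension of exponent $\ell$ of $K'$
is tame, with group $\Delta\cong(\ZZ/\ell)^2$. Let
$B=\FF_\ell[\Delta]/\FF_\ell$. For every subgroup $\Delta'$ of $\Delta$ we have
$\HH^1(\Delta',B)=\HH^2(\Delta',\FF_\ell)$. The cup product of two independent
characters thus gives a nonzero class
$\beta\in\HH^1(\Delta,B)\subset\HH^1(K',B)$. As $\ell$ is odd, $\beta$ vanishes
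on all cyclic subgroups.

Let $A'=\Hom(B,\mu_\ell)$ and $T\in\HH^1(K'(t),A')$. Consider a closed point
of $\PP^1_{K'}$, with residue field $\kappa$. The residue of $\beta\cup T$
there is the image of $\beta$ under a $\gal_\kappa$-equivariant map
$B\to\ZZ/\ell$. This is a character of $\gal_\kappa$ which vanishes on all
procyclic subgroups, so it is zero. Hence $\beta\cup T$ is constant. Cup
product with $\beta$ therefore induces a map
$\HH^1(K',A')/\re\to(\Br K')[\ell]$, and this map is onto by Tate duality. By
Shapiro's lemma we may take $A=(\mathrm R_{K'/K}A')^m$.
\end{proof}

\section{Wild inertia: proof of Theorem \ref{wild}}\label{SecWild}

\subsection{Fixed points.}\label{fixed}
Let $G$ have order prime to $p$. Let $F\supset K$ be a field such that
$\gal_F$ has a normal pro-$p$ subgroup $Q$ whose image in $\gal_K$ is $P$.

If $T$ is a $G$-torsor over $F$, then $T^Q\neq\emptyset$, because $|T|$ is
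prime to $p$. So $T^Q$ is a $G^P$-torsor which induces $T$. Conversely, $Q$
acts on any $G^P$-torsor through its automorphism group, which has order prime
to $p$; it therefore acts trivially. We conclude that
\begin{equation}\label{bij}
\HH^1(F,G^P)\longrightarrow\HH^1(F,G)\quad\text{is bijective.}
\end{equation}

This applies to $F=K$. It also applies, for $0<\rho<\infty$, to the completion
$K_\rho$ of $K(t)$ for the norm $|\sum a_it^i|=\max|a_i|\rho^i$. Indeed, the
extension $K_\rho\ol K/K_\rho$ has group $\gal_K$. An element $\gamma$ lies in
$P$ if and only if $|\gamma a-a|<|a|$ for all nonzero $a\in\ol K$. This
inequality extends to nonzero polynomials, and then to all nonzero elements of
$K_\rho\ol K$. So $P$ is the wild inertia group of $K_\rho\ol K/K_\rho$, and we
can take for $Q$ the absolute wild inertia group of $K_\rho$.

\subsection{Equivariant lifting.}\label{lifting}
Let $e$ be prime to $p$. Let $L=K_1(\varpi^{1/e})$, where $K_1/K$ is finite
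unramified and contains $\mu_e$. Write $\Gamma=\gal(L/K)$, and let $\omega$ be
a power of $\varpi^{1/e}$. We let $\Gamma$ act semilinearly on
$\PP^1_{O_L}$, with coordinate $z$, in such a way that $t=z/\omega$ is fixed.
Let $H$ be a tame group split by $L$.

Consider a $\Gamma$-equivariant $H$-torsor on the complement of a finite,
reduced, $\Gamma$-stable subscheme $Z$ of the special fibre. Away from $0$ and
$\infty$, the scheme $Z$ has an equation $g(z^{e'})=0$, where $g$ is a
separable polynomial over $k$ and $e'$ is the order of the action of inertia on
$z$. Lifting $g$ to $O_K$, we obtain a $\Gamma$-stable lift of $Z$ which is
\'etale over $O_L$.

By Grothendieck's theory of tame covers \cite[XIII, \S\,2]{SGA}, restriction
to the special fibre is an equivalence for $H$-torsors on the complement of
this lift. So our torsor lifts together with its $\Gamma$-action. The generic
fibre of the lift descends to an $H$-torsor on an open subset of $\PP^1_K$,
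with coordinate $t$.

\subsection{Irrational radii.}
Let $H$ be tame. For $A\in\HH^1(K(t),H)$, denote by $[A]\in\HH^1(K,H)/\re$ the
common class of the fibres of $A$ at rational points.

Call $\rho$ \emph{irrational} if no positive integral power of $\rho$ lies in
$|K^*|$. In that case $K_\rho$ has residue field $k$ and value group
$|K^*|\times\rho^\ZZ$. Its maximal tame extension is generated by that of $K$
and by the roots of $t$ of order prime to $p$. Its tame Galois group is thus
the quotient of $\pi_1(\mathbb G_{\mathrm m,K})=\wh\ZZ(1)\rtimes\gal_K$ by the
pro-$p$ group $\ZZ_p(1)\rtimes P$. Hence every class in $\HH^1(K_\rho,H)$ comes
from a unique class $A$ on $\mathbb G_{\mathrm m,K}$. Sending it to $[A]$
defines a map
\[
s_\rho:\HH^1(K_\rho,H)\longrightarrow\HH^1(K,H)/\re .
\]

\begin{lem}\label{algebraize}
Let $H$ be tame, let $0<\rho<\infty$, and let $\xi\in\HH^1(K_\rho,H)$. There is
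a class $A\in\HH^1(K(t),H)$ which induces $\xi$ and satisfies
$s_{\rho'}(A)=[A]$ for all irrational $\rho'$.
\end{lem}
\begin{proof}
If $\rho$ is irrational, take the class on $\Gm$ which induces $\xi$. Suppose
that it is not.

The substitution $t\mapsto t^p$ makes $K_\rho$ an extension of degree $p$ of
$K_{\rho^p}$. Either its ramification index is $p$, or its residue extension is
inseparable of degree $p$. The two fields therefore have the same tame Galois
group. Moreover, the required property of $A$ is stable under this pull-back.
So we may assume that $\rho^j\in|K^*|$ for some $j$ prime to $p$.

Choose $L$ and $\omega$ as in \ref{lifting}, with $|\omega|=\rho^{-1}$. Then
$LK_\rho$ is the completion of $L(z)$ at the generic point of the special
fibre. By Abhyankar's lemma we may enlarge $L$ so that $\xi$ becomes unramified
over $LK_\rho$. Its reduction is a $\Gamma$-equivariant torsor on the
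complement of some $Z\supset\{0,\infty\}$. Let $A$ be the class given by
\ref{lifting}. It induces $\xi$, because an unramified torsor over $LK_\rho$ is
functorially determined by its reduction.

The categories of $H$-torsors over $O_L[\![z]\!][1/z]$ and over $O_L[z,1/z]$
are both equivalent, by restriction, to that of $H$-torsors over
$k_L(\!(z)\!)$; this is Abhyankar's lemma again. So there is a torsor $A^-$ on
$\mathbb G_{\mathrm m,K}$ which is $\Gamma$-equivariantly isomorphic to $A$
over $L\otimes_{O_L} O_L[\![z]\!][1/z]$. It follows that $A$ and $A^-$ agree
over $K_{\rho'}$ for $\rho'<\rho$. They also agree at the rational points with
$0<|t|<\rho$. Hence $s_{\rho'}(A)=[A^-]=[A]$ for irrational $\rho'<\rho$. The
same argument at $\infty$ deals with $\rho'>\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{wild}.}
Surjectivity follows from (\ref{bij}). For injectivity, let $T$ be a
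$G$-torsor on an open subset of $\PP^1_K$, with fibres $X$ at $0$ and $Y$ at
$\infty$. We must show that $X^P$ and $Y^P$ are R-equivalent under the tame
group $H=G^P$.

Let $\xi_\rho\in\HH^1(K_\rho,H)$ correspond to $T$ under (\ref{bij}). For
$0<\rho<\infty$, choose $A_\rho$ for $\xi_\rho$ as in \ref{algebraize}. Let
$A_0$ and $A_\infty$ be the constant torsors $X^P$ and $Y^P$.

Fix $\rho\in[0,\infty]$, and consider the finite \'etale cover
$\Isom(A_\rho\times^HG,T)$ of an open subset of $\PP^1_K$. It has a section
over the completed residue field of the point of radius $\rho$ of the Berkovich
line. (For $\rho=0$ or $\infty$ this field is $K$.) Such a section extends to a
neighbourhood of the point \cite[Theorem 3.4.1]{Be}. By (\ref{bij}), the class
$A_\rho$ then induces $\xi_{\rho'}$ for all $\rho'$ close to $\rho$. So
\[
s_{\rho'}(\xi_{\rho'})=[A_\rho]
\quad\text{for all irrational $\rho'$ close to $\rho$.}
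\]
Irrational radii are dense, so $\rho\mapsto[A_\rho]$ is locally constant on
$[0,\infty]$. Therefore $[A_0]=[A_\infty]$.\qed

\section{Applications: proofs of Theorems \ref{example} and \ref{linear}}
\label{SecApp}

In this section we assume Theorem \ref{main}.

\begin{prop}\label{rational}
Let $G$ have order prime to $p$, and let $q$ be arbitrary. Then Brauer
equivalent $G$-torsors are rationally equivalent.
\end{prop}
\begin{proof}
Let $X,Y$ be the torsors, and let $x,y\in V_G(K)$ represent them. They become
isomorphic over every point of the scheme $\Isom(X,Y)$, which has degree $|G|$.
So $|G|$ kills the class of $x-y$.

The group $\gal_K/P$ has $p$-cohomological dimension $1$, so $P$ has a closed
complement $C$. Let $P_0$ be the kernel of the action of $P$ on $G$, and let
$L$ be the fixed field of $P_0C$. Then $[L:K]$ is a power of $p$, and $G_L$ is
tame. By \ref{basechange} and \ref{main}, the torsors become R-equivalent over
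the unramified extension of degree $f$ of $L$, for every large $f$. Thus
$f[L:K]$ kills $x-y$ for every large $f$. As $|G|$ is prime to $p$, the class
of $x-y$ is zero.
\end{proof}

\subsection{Proof of Theorem \ref{example}.}
Choose an odd prime $\ell\equiv1\bmod p$. By local class field theory there is
a character $\psi:\gal_K\to\FF_\ell^*$ of order $p$ which is nontrivial on $P$.
Take $A$ as in \ref{abelian}. Let $G$ be the set $A\times A\times\FF_\ell$,
with group law and Galois action
\begin{align*}
(a,b,c)(a',b',c')&=(a+a'+cb',\ b+b',\ c+c'),\\
\gamma(a,b,c)&=(\gamma a,\ \psi(\gamma)\,\gamma b,\ \psi(\gamma)^{-1}c).
\end{align*}
Both $G^P$ and the commutator subgroup of $G$ are equal to the first factor
$A$. So (iii) follows from \ref{wild}.

The subgroup $c=0$ is abelian and normal, with cyclic quotient. By Bogomolov
\cite[Lemma 4.9]{Bo}, this implies $\Br(V_G^c)_{\ol K}=0$. The invertible
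functions on $(V_G)_{\ol K}$ are constant, and its Picard group is
$\wh G=\Hom(G/A,\mu_\ell)$. Hence $\Br V_G^c/\Br K$ embeds in
$\HH^1(K,\wh G)$. Now $P$ acts on $\wh G$ through $\psi$ and $\psi^{-1}$, so
$\wh G^P=0$. Since $P$ is a pro-$p$ group, it follows that $\HH^1(K,\wh G)=0$.
This proves (i), and (ii) follows by \ref{rational}.\qed

\subsection{Proof of Theorem \ref{linear}.}
We use the following bounded form of reduction to finite subgroups
\cite[Proposition 4.4]{BDR}; see also \cite{CGR,LA}. Suppose that $H^0$ is
reductive. Let $T$ be a maximal torus, of dimension $r$, whose splitting field
has degree $d_T$. Let $w$ be the order of $N_H(T)/T$. Then $H$ has a finite
$K$-subgroup $S$, of order at most $w^{2r+1}d_T^{2r}$, such that
$\HH^1(F,S)\to\HH^1(F,H)$ is onto for every field $F\supset K$.

Passing to a Levi subgroup gives such an $S$ for any $H$. Since $d_T$ is the
order of a finite subgroup of $\mathrm{GL}_r(\ZZ)$, we have $|S|\leq n$ for some
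$n$ depending only on $d$. Assume that $p>\max(n,q_0(n))$. Then $p$ divides
neither $|S|$ nor $|\Aut S(\ol K)|$, so $S$ is tame.

The generic fibre of $\SL_a\to V_H$ reduces to $S$. In other words,
$V_S\to V_H$ has a rational section $f$. Given two Brauer equivalent
$H$-torsors, we may represent them by points $x,y$ at which $f$ is defined,
because the orbits of $\SL_a(K)$ are Zariski dense. The rational map
$f:V_H^c\dashrightarrow V_S^c$ is defined in codimension one, so by purity
$f^*$ sends $\Br V_S^c$ into $\Br V_H^c$. Hence $f(x)$ and $f(y)$ define Brauer
equivalent $S$-torsors. These are R-equivalent by \ref{main}, and they induce
the given $H$-torsors.\qed

\section{Links: generalities}\label{SecLinks}

\subsection{Notation and conventions.}\label{conv}
In \S\S\,\ref{SecLinks}--\ref{SecMarked}, $G$ is a tame group of order $n>1$,
and $Y$ is a $G$-torsor over $K$.

Fix compatible roots of $\varpi$ of all orders prime to $p$. The group
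$\cG=\gal_K/P$ is then the semidirect product of
$I=\varprojlim_{p\nmid j}\mu_j$ by the procyclic group generated by the
Frobenius element $\sigma$ which fixes these roots. Let $s$ be the coordinate
on $\Gm$ over $k$. Matching the roots of $s$ with those of $\varpi$ identifies
$\cG$ with the tame fundamental group of $\Gm$ over $k$. So $G$ and $Y$ define
a group scheme and a torsor on that curve, which we denote by the same letters.

Choose a point of $Y(\ol K)$. It determines a section
$y:\cG\to G\rtimes\cG$. Choose also an embedding of $W(\ol k)$ in $\CC$. It
determines a generator $\tau$ of $I$. We put
\[
\theta(g)=\tau^{-1}g\tau\quad(g\in G),\qquad\quad
y(\tau)=\tau b\quad(b\in G).
\]

\begin{defi}
Let $k'$ be $k$ or $\ol k$. A \emph{link of degree $r$} over $k'$ consists of
a reduced divisor $D$ of degree $r$ on $\Gm$ over $k'$, a $G$-torsor $T$ on
$\Gm\smallsetminus D$, a trivialization of $T$ over $k'(\!(s)\!)$, and an
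isomorphism $T\cong Y$ over $k'(\!(1/s)\!)$.
\end{defi}

\subsection{The moduli space.}\label{moduli}
Let $e$ be the prime-to-$p$ part of $n!$, so that $I$ acts on $G$ and $Y$
through $\mu_e$. Pull back a link over $\ol k$ by $s=z^e$, and let $D'$ be the
preimage of $D$. We obtain a torsor on $\PP^1\smallsetminus D'$ under a
constant group, together with identifications of its fibres at $0$ and $\infty$
with $G$ and $Y$.

Such objects have no nontrivial automorphisms. By \cite[XIII, \S\,2]{SGA} they
are parametrized, over $\ZZ[1/ne,\mu_e]$, by a finite \'etale cover of the
space of reduced divisors $D$ of degree $r$ on $\Gm$. The group $\mu_e$ acts on
this cover, through its actions on $z$, $G$ and $Y$. By descent, the links are
its fixed points. They form an open and closed subscheme $\cH_r$. The action of
$\sigma$ on $\ol k$, $G$ and $Y$ descends $(\cH_r)_{\ol k}$ to a smooth
$k$-scheme of dimension $r$, whose $k$-points are the links over $k$.

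The space of ordered configurations in $\Gm$ has a smooth compactification with
relative normal crossings boundary. Over $W(\ol k)$, any finite \'etale cover
of it is tame along the boundary, since the generic characteristic is $0$. The
specialization theorem for the tame fundamental group (\emph{loc.\ cit.})
therefore identifies the connected components of $(\cH_r)_{\ol k}$ with those
of $(\cH_r)_\CC$.

\begin{lem}\label{linkR}
If there is a link over $k$, then $Y$ is elementarily R-equivalent to the
trivial torsor.
\end{lem}
\begin{proof}
In \ref{lifting}, take $\omega=\varpi^{1/e}$, and take $K_1$ so large that $L$
splits $G$ and $Y$. The pull-back of the link by $s=z^e$ is a
$\Gamma$-equivariant $G$-torsor on $\PP^1_{k_L}\smallsetminus D'$. Its fibres
at $0$ and $\infty$ are the $\Gamma$-sets $G$ and $Y$, with their $G$-actions.
The same is then true of its lift. After descent to $K$, the fibres at $t=0$
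and $t=\infty$ are the trivial torsor and $Y$.
\end{proof}

\subsection{Monodromy.}\label{monodromy}
Over $\CC$, take base points on the positive real axis near $0$ and near
$\infty$. Let $\alpha$ and $\beta$ be the counterclockwise circles about $0$
through them. Choose a standard system of loops $\gamma_1,\dots,\gamma_r$
around the points of $D$, and a path $\delta$ between the base points, with
\[
\alpha\gamma_1\cdots\gamma_r=\delta\beta\delta^{-1}.
\]
We require $\delta$ to be homotopic in $\CC^*$ to the real segment.

The monodromy of a link takes values in $G\rtimes I$. It sends $\alpha$ to
$\tau$ and $\beta$ to $y(\tau)$, and it sends $\gamma_i$ and $\delta$ to
elements $g_i$ and $h$ of $G$. Links with divisor $D$ thus correspond to the
tuples $(g_1,\dots,g_r;h)$ in $G$ such that
\begin{equation}\label{tuple}
\theta(h)^{-1}g_1\cdots g_r\,h=b .
\end{equation}
After lifting $D$ to $W(\ol k)$, the same description holds over $\ol k$. We
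shall only consider tuples in which all $g_i\neq1$.

The following two moves do not change the connected component of $\cH_r$:
\begin{enumerate}
\item[(a)] replace $(g_i,g_{i+1})$ by $(g_ig_{i+1}g_i^{-1},g_i)$;
\item[(b)] replace $(g_1,\dots,g_r;h)$ by $(g_2,\dots,g_r,g;g^{-1}h)$, where
$g=\theta^{-1}(g_1)$.
\end{enumerate}
Move (a) exchanges two adjacent points. Move (b) takes one point once around
$0$. Indeed, if $\gamma=\alpha\gamma_1\alpha^{-1}$, then
$(\gamma_2,\dots,\gamma_r,\gamma;\gamma^{-1}\delta)$ is again a system of the
above kind.

\section{Links with many branch points}\label{SecBraids}

\subsection{The invariant.}\label{invariant}
Let $U$ be the group with generators $[g]$, for $g\in G\smallsetminus\{1\}$, and
relations $[g][g'][g]^{-1}=[gg'g^{-1}]$. The kernel $N$ of $U\to G$ is central.
The group $U^{\rm ab}$ is free on the nontrivial conjugacy classes of $G$; the
image of an element in it is called its \emph{multidegree}. The automorphism
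$\theta$ acts on $U$. Put $N_\theta=N/(\theta-1)N$, and let $\Sigma$ be the
preimage of $b$ in $U$, taken modulo $(\theta-1)N$. It is a torsor under
$N_\theta$.

Let $\cC$ be the set of orbits of $G\rtimes I$ on $G\smallsetminus\{1\}$. The
multidegree induces maps $\deg$ from $\Sigma$ and from $N_\theta$ to
$\ZZ^\cC$. The transfer $U^{\rm ab}\to N$, $u\mapsto u^n$, commutes with
$\theta$. Consequently
\begin{equation}\label{killed}
\text{the kernel and cokernel of }\deg:N_\theta\to\ZZ^\cC
\text{ are killed by }n.
\end{equation}

To a tuple $u$ satisfying (\ref{tuple}) we attach
\[
w(u)=\theta(\wt h)^{-1}[g_1]\cdots[g_r]\,\wt h\ \in\ \Sigma,
\]
where $\wt h\in U$ is any lift of $h$. The vector $\deg w(u)$ counts the $g_i$
in each orbit.

\begin{prop}\label{stable}
There is an integer $M$, depending only on $n$, with the following property.
Let $w\in\Sigma$, and suppose that all coordinates of $\deg w$ are at least
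$M$. Then there are tuples $u$ with $w(u)=w$, and any two of them are related
by the moves {\rm(a)}, {\rm(b)} and their inverses.
\end{prop}
\begin{proof}
We use the Conway--Parker theorem in the form \cite[Theorem 3.1]{Wo}. It gives
an integer $M_0\geq1$ such that $(g_i)\mapsto[g_1]\cdots[g_r]$ is a bijection
between the following two sets: the classes under (a) of sequences in
$G\smallsetminus\{1\}$ which meet each nontrivial conjugacy class at least
$M_0$ times, and the elements of $U$ whose multidegree has all coordinates at
least $M_0$. (Such sequences generate $G$, by Jordan's lemma.)

Consider the pairs $(\Pi,h)\in U\times G$ such that the image of $\Pi$ in $G$
is $\theta(h)bh^{-1}$. The group $U$ acts on them by
\[
(\Pi,h)\cdot v=(\theta(v)^{-1}\Pi v,\ \ol v^{\,-1}h),
\]
where $\ol v$ is the image of $v$ in $G$. Every orbit contains a pair with
$h=1$, and in this way the orbits correspond to the elements of $\Sigma$. A
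tuple $u$ gives the pair $([g_1]\cdots[g_r],h)$, whose orbit is $w(u)$. Move
(a) fixes this pair, and move (b) acts on it by $[g]$.

Suppose that the multidegree of $u$ has all coordinates greater than $M_0$. By
the Conway--Parker theorem, moves of type (a) can bring any prescribed element
$\neq1$ into first position. So the action of \emph{any} generator $[g]$ on
the pair of $u$ is realized by moves.

Call a pair \emph{balanced} if the coordinates of its multidegree differ by at
most $1$ along each $\theta$-orbit of conjugacy classes. Every orbit of pairs
contains a balanced one. Moreover, every tuple can be balanced by moves: one
brings a conjugate of a given entry to the front, and applies (b) to shift it
to the next class. In the orbit $w$, a balanced pair has all coordinates at
least $M/n-1$. For large $M$ it therefore comes from a tuple. This proves
existence.

Now take two balanced tuples with invariant $w$. Their pairs differ by some
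$v\in U$. The image of the multidegree of $v$ under $1-\theta$ has coordinates
in $\{0,\pm1\}$. We claim that the elements $v$ with this property fill
finitely many cosets of the fixed subgroup $N^\theta$. Indeed, the kernel of
the multidegree is finite, by Schur's theorem. Furthermore the elements
$z_C=\prod_{g\in C}[g]^n$, for $C\in\cC$, lie in $N^\theta$, and their
multidegrees span a subgroup of finite index in $(U^{\rm ab})^\theta$. This
proves the claim.

The group $N^\theta$ acts trivially on pairs. Multiplying by a power of
$\prod_Cz_C$ turns any element of $U$ into a product of generators $[g]$. So we
may assume that $v$ is a product of at most $M_1$ generators, where $M_1$
depends only on $(G,\theta)$. If $M\geq n(M_0+M_1+2)$, these generators can be
realized by moves, one after the other. We arrive at two tuples with the same
pair, and these are related by moves of type (a). Finally, there are only
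finitely many $(G,\theta)$ of order $n$.
\end{proof}

\section{Marked extensions and the action of Frobenius}\label{SecMarked}

The definition of $w$ involves $\tau$ and a system of loops. To make Frobenius
act on it, we need an intrinsic description.

\subsection{The group $\fM$.}
Put $\mu=\ol k^{\,*}$, and identify it with the group of roots of unity of
order prime to $p$ in $\ol K$. Let $\Lambda$ be the group of continuous
homomorphisms $I\to\mu$. It is divisible, $\sigma$ acts trivially on it, and
its endomorphism ring is $\ZZ'=\prod_{\ell\neq p}\ZZ_\ell$.

Consider central extensions $\wt G$ of the abstract group $G$ by $\mu$,
equipped with lifts $\wt\varphi$ of all continuous $\varphi:I\to G$. We impose
the conditions of \ref{marked}, except for Galois equivariance, and we speak
again of marked extensions. The rule
$[\varphi(\tau)]\mapsto\wt\varphi(\tau)$ defines a homomorphism $U\to\wt G$.
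Thus marked extensions are exactly the push-outs of $U$ by characters
$\chi:N\to\mu$, and they have no nontrivial automorphisms.

The group $\cG$ acts on $G$, $I$ and $\mu$. It therefore acts on the classes of
marked extensions, by transport of structure. A class is fixed by $I$ if and
only if $\chi$ factors through $N_\theta$. In that case the action of $I$ lifts
uniquely to an action on $\wt G$ which preserves the marking.

Let $\fM$ be the group, under Baer sum, of classes of pairs
$m=(\wt G,\wt y)$. Here $\wt G$ is an $I$-invariant marked extension, and
$\wt y:I\to\wt G\rtimes I$ is a continuous homomorphism lifting $y|_I$. Giving
$\wt y$ amounts to giving a lift $\wt b\in\wt G$ of $b$, through
$\wt y(\tau)=\tau\wt b$. We obtain an exact sequence
\begin{equation}\label{seq}
0\longrightarrow\Lambda\longrightarrow\fM\longrightarrow
\Hom(N_\theta,\mu)\longrightarrow0 .
\end{equation}

Conjugation by $\wt y(\tau)$ preserves the marking. So if $g\in G$ commutes
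with $y(\tau)$, then the lifts of $g$ commute with $\wt y(\tau)$. It follows
that $m$ provides a \emph{distinguished lift} of every $G$-conjugate of $y|_I$,
namely the corresponding conjugate of $\wt y$. For the same reason, every
conjugate of the standard section $I\to G\rtimes I$ has a distinguished lift.

Since $y$ is defined on all of $\cG$, transport of structure by $\sigma$ takes
$y|_I$ to one of its $G$-conjugates. Using distinguished lifts, we obtain an
action of $\sigma$ on $\fM$. It is trivial on $\Lambda$.

\subsection{The completed torsor.}\label{completed}
Let $\wh\Sigma$ be the set of homomorphisms $\fM\to\Lambda$ which are the
identity on $\Lambda$. By (\ref{seq}) it is a torsor under the dual of
$\Hom(N_\theta,\mu)$. Using $\tau$, we identify this dual with
$\wh N=N_\theta\otimes\ZZ'$. The element $\sigma$ acts compatibly on
$\wh\Sigma$ and on $\wh N$.

Let $w\in\Sigma$ and $m\in\fM$, and let $w_m$ be the image of $w$ in $\wt G$.
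Define $\langle w,m\rangle\in\Lambda$ by
\[
\langle w,m\rangle(\tau)=\wt b\,w_m^{-1}.
\]
This gives a map $\Sigma\to\wh\Sigma$. We choose the sign of the above
identification so that it is compatible with $N_\theta\to\wh N$. By
(\ref{killed}) the group $N_\theta$ has no $p$-torsion, so the map is
injective.

Let $C\in\cC$ and $\lambda\in\Lambda$. Define $m_{C,\lambda}\in\fM$ by taking
$\wt G=G\times\mu$ and $\wt b=(b,1)$, with $\wt\varphi=(\varphi,\lambda)$ if
$\varphi(\tau)\in C$, and $\wt\varphi=(\varphi,1)$ otherwise. Then
\[
\langle w,m_{C,\lambda}\rangle=-(\deg w)_C\,\lambda .
\]
This formula extends $\deg$ to a map $\wh\Sigma\to(\ZZ')^\cC$. Let $\sigma$ act
on $\cC$, viewed as a set of orbits of homomorphisms $I\to G$. Then
$\sigma m_{C,\lambda}=m_{\sigma C,\lambda}$, so $\deg$ commutes with $\sigma$.

The kernel and cokernel in (\ref{killed}) are unchanged by tensoring with
$\ZZ'$. Hence \emph{$\Sigma$ is the set of elements of $\wh\Sigma$ whose degree
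lies in $\ZZ^\cC$.}

\begin{lem}\label{equivariance}
For a link $u$ over $\ol k$ with all $g_i\neq1$, the element
$w(u)\in\wh\Sigma$ does not depend on the choices made in \ref{monodromy}, and
$w(\sigma u)=\sigma w(u)$.
\end{lem}
\begin{proof}
Let $\pi$ be the prime-to-$p$ fundamental group of $\Gm\smallsetminus D$ over
$\ol k$, and let $f:\pi\to G\rtimes I$ be the monodromy of $u$. Fix $m\in\fM$.
As $\pi$ is free, $f$ lifts to $\wt f:\pi\to\wt G\rtimes I$.

Each $v\in D\cup\{0,\infty\}$ has an inertia homomorphism $i_v:I\to\pi$, which
is canonical up to conjugation. For $v\in D$, the map $fi_v$ takes values in
$G$, so the marking lifts it. The map $fi_0$ is conjugate to the standard
section, and $fi_\infty$ is conjugate to the inverse of $y|_I$. So each $fi_v$
has a distinguished lift. The map $\wt fi_v$ is the product of that lift and
some $\lambda_v\in\Lambda$. The sum $\sum_v\lambda_v$ does not depend on
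$\wt f$, because $\prod_vi_v$ is trivial in $\pi^{\rm ab}$.

To compute this sum, let $\wt f$ send $\alpha$ to $\tau$, and each $\gamma_i$
to the marked lift of $g_i$. Then $\lambda_v=0$ for $v\neq\infty$. Moreover
\[
\wt f(\alpha\gamma_1\cdots\gamma_r)=\wt h\,\tau\,w(u)_m\,\wt h^{-1},
\]
whereas the distinguished lift is $\wt h\,\tau\,\wt b\,\wt h^{-1}$. Since
$i_\infty(\tau)=(\alpha\gamma_1\cdots\gamma_r)^{-1}$, we find
\[
\sum_v\lambda_v=\langle w(u),m\rangle .
\]
The left side is defined without any choice. It is therefore unchanged when $u$
and $m$ are both transported by $\sigma$. That is,
$\langle w(\sigma u),\sigma m\rangle=\langle w(u),m\rangle$.
\end{proof}

\section{A rational component; proof of Theorem \ref{main}}\label{SecProof}

We keep the notation of \ref{conv} in the next two statements.

\begin{lem}\label{fixedpoint}
If $Y$ is Brauer equivalent to the trivial torsor, then $\sigma$ has a fixed
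point in $\wh\Sigma$.
\end{lem}
\begin{proof}
We have to extend the identity of $\Lambda$ to a homomorphism
$\fM/(\sigma-1)\fM\to\Lambda$. As $\Lambda$ is divisible, it suffices to show
that $\Lambda\cap(\sigma-1)\fM=0$.

Suppose that $m=(\wt G,\wt y)$ satisfies $\sigma m-m\in\Lambda$. Then the
marked extension $\wt G$ is invariant under both $I$ and $\sigma$. It has no
automorphisms, so $I$ and $\sigma$ act on it, compatibly with the marking and
with their actions on $G$ and $\mu$.

The images of the $\wt\varphi$ generate a finite stable subgroup of $\wt G$,
which maps onto $G$. This subgroup $\wt G_1$ is a central extension of $G$ by
some $\mu_j$, with $j$ prime to $p$. The action on $\wt G_1$ is determined by
the actions on $G$ and on a finite quotient of $I$, so it extends continuously
to $\cG$. Thus $\wt G_1$ is a marked central extension of $K$-group schemes.

By \ref{liftmarked}, $Y$ lifts to a $\wt G_1$-torsor. The group $P$ acts
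trivially on this torsor, by \ref{fixed}. So $y$ lifts to a section
$y':\cG\to\wt G_1\rtimes\cG$. The element $m'=(\wt G,y'|_I)$ is then fixed by
$\sigma$. Since $m-m'\in\Lambda$, we get $\sigma m=m$.
\end{proof}

\begin{prop}\label{component}
Suppose that $Y$ is Brauer equivalent to the trivial torsor. Then, for some
$r\leq n(M+n^2)$, the scheme $(\cH_r)_{\ol k}$ has a connected component which
is defined over $k$.
\end{prop}
\begin{proof}
Let $w_0\in\wh\Sigma$ be fixed by $\sigma$. There is a unique $d\in\ZZ^\cC$
with coordinates in $[M,M+n^2)$ and with $d\equiv\deg w_0\bmod n^2$. By
uniqueness it is fixed by $\sigma$. Write $d-\deg w_0=n^2d'$; then $d'$ is
fixed too.

By (\ref{killed}) we have $nd'=\deg\nu$ for some $\nu\in\wh N$. The element
$\sigma\nu-\nu$ has degree $0$, so it is killed by $n$. Hence $w=w_0+n\nu$ is
fixed by $\sigma$. Its degree is $d$, so it lies in $\Sigma$ by
\ref{completed}.

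Put $r=\sum_Cd_C$. By \ref{stable} there is a link $u$ of degree $r$ over
$\ol k$ with $w(u)=w$. By \ref{equivariance} we also have $w(\sigma u)=w$. It
follows from \ref{stable}, \ref{monodromy} and \ref{moduli} that $u$ and
$\sigma u$ lie on the same connected component. That component is therefore
stable under $\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
Clearly (i) implies (ii). Theorem \ref{wild} shows that (ii) implies (iii).

Assume (iii). An elementary R-equivalence between $X^P$ and $Y^P$ induces one
between $X$ and $Y$. So we may assume that $G$ is tame, and of course
nontrivial.

As in \cite[1.4.2]{MB}, we now replace $G$ by the tame group $G'=\Aut_G(X)$, and
$Y$ by $\Isom_G(X,Y)$. This operation respects elementary R-equivalence. It
also respects Brauer equivalence, because $G'$ is the stabilizer in $\SL_a$ of
a point of $V_G$ representing $X$, so that $V_{G'}=V_G$. We are reduced to the
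case where $X$ is trivial.

Let $Z$ be the smooth, geometrically connected $k$-variety of dimension $r$
provided by \ref{component}. The integer $r$ is bounded in terms of $n$. There
are finitely many possibilities for $e$, and for $G$ and $Y$ with their actions
of $\mu_e$. So $Z_{\ol k}$ is a connected component of a geometric fibre of one
of finitely many schemes of finite type over $\ZZ$. The sum of its Betti numbers
with compact supports is thus at most some $B(n)$. By the trace formula and
Deligne's bounds \cite{De},
\[
|Z(k)|\ \geq\ q^r-B(n)\,q^{r-1/2}.
\]
If $q>B(n)^2$, there is therefore a link over $k$. Lemma \ref{linkR} now gives
(i).\qed

\begin{thebibliography}{EVW}

\bibitem[Be]{Be} V.~Berkovich, \'Etale cohomology for non-Archimedean analytic
spaces, \textsl{Publ. Math. IH\'ES} 78 (1993), 5--161.

\bibitem[Bo]{Bo} F.~Bogomolov, The Brauer group of quotient spaces by linear
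group actions, \textsl{Math. USSR Izv.} 30 (1988), 455--485.

\bibitem[BDR]{BDR} M.~Borovoi, C.~Daw and J.~Ren, Conjugation of semisimple
subgroups over real number fields of bounded degree, arXiv:1802.05894.

\bibitem[CGR]{CGR} V.~Chernousov, P.~Gille and Z.~Reichstein, Resolving
$G$-torsors by abelian base extensions, \textsl{J. Algebra} 296 (2006),
561--581.

\bibitem[CT]{CT} J.-L.~Colliot-Th\'el\`ene, Rational connectedness and Galois
covers of the projective line, \textsl{Ann. of Math.} 151 (2000), 359--373.

\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, Principal
homogeneous spaces under flasque tori: applications, \textsl{J. Algebra} 106
(1987), 148--205.

\bibitem[De]{De} P.~Deligne, La conjecture de Weil II, \textsl{Publ. Math.
IH\'ES} 52 (1980), 137--252.

\bibitem[EL]{EL} J.~Ellenberg and A.~Landesman, Homological stability for
generalized Hurwitz spaces and Selmer groups in quadratic twist families over
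function fields, arXiv:2310.16286.

\bibitem[EVW]{EVW} J.~Ellenberg, A.~Venkatesh and C.~Westerland, Homological
stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function
fields, II, arXiv:1212.0923v1 (cited for attribution only).

\bibitem[Gi]{Gi} P.~Gille, R-\'equivalence sur les $G$-rev\^etements sur les
corps locaux non archim\'ediens, \textsl{J. Number Theory} 91 (2001), 284--292.

\bibitem[KS]{KS} J.~Koll\'ar and E.~Szab\'o, Rationally connected varieties
over finite fields, \textsl{Duke Math. J.} 120 (2003), 251--267.

\bibitem[LA]{LA} G.~Lucchini Arteche, Extensions of algebraic groups with
finite quotient and nonabelian 2-cohomology, arXiv:1503.06582.

\bibitem[MB1]{MB} L.~Moret-Bailly, Sur la R-\'equivalence de torseurs sous un
groupe fini, \textsl{J. Number Theory} 99 (2003), 383--404.

\bibitem[MB2]{MB2} L.~Moret-Bailly, R-\'equivalence simultan\'ee de torseurs:
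un compl\'ement \`a l'article de P.~Gille, \textsl{J. Number Theory} 91 (2001),
293--296.

\bibitem[Sa]{Sa} T.~Santens, The leading constant in Malle's conjecture over
function fields, arXiv:2512.12838.

\bibitem[Se]{Se} J.-P.~Serre, \textsl{Cohomologie galoisienne}, 5th edition,
Lecture Notes in Math. 5, Springer, 1994.

\bibitem[SGA1]{SGA} A.~Grothendieck, \textsl{Rev\^etements \'etales et groupe
fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Wo]{Wo} M.~M.~Wood, An algebraic lifting invariant of Ellenberg,
Venkatesh, and Westerland, \textsl{Res. Math. Sci.} 8 (2021), Paper 21.

\end{thebibliography}
\end{document}
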